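\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsfonts,cite,url}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newenvironment{Proof}{\medskip\par\noindent{\bf Proof:\,}\,}{{\mbox{\,$\blacksquare$}\par\medskip}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\Sim}{\mathsf{Sim}}
\allowdisplaybreaks

\begin{document}

\title{Private Information Retrieval with Polylogarithmic Communication from Two Databases, and from Byzantine and Colluding Databases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider information-theoretic private information retrieval (PIR) of one out of $M$ bits from $N$ replicated databases, counting both the upload and the download. It is a long-standing question whether a fixed number of databases allows a cost polylogarithmic in $M$. The best known cost is $2^{O((\log\log M)^2)}$. We show that two databases suffice if the user may interact with them. Our scheme exchanges $O(\lambda^2\log^{34}M)$ bits in $O(\log\log M)$ rounds, and its error probability and privacy leakage are at most $2^{-\lambda}$. We then allow $T$ colluding databases, which may deviate from the scheme, and $B$ Byzantine databases. For fixed $N,T,B$, we show that polylogarithmic cost is possible if and only if $N>B+\max\{B,T\}$. It also follows that a fixed number of parties can securely compute any Boolean function with polynomial communication. Our achievable scheme rests on a one-sided test, which checks a guess of a stored bit and hides the position of that bit whenever the guess is right. The user guesses the answers of $O(\log\log M)$ virtual databases one at a time, and abandons the attempt at the first wrong guess. The single-round problem remains open.
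\end{abstract}

\section{Introduction}
In private information retrieval (PIR), a user wants one of $M$ messages that are stored at each of $N$ databases, and no database should learn which one. Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS} posed the problem. They showed that a single database must send everything it stores, whereas two databases that do not communicate can serve a one-bit message with $O(M^{1/3})$ bits of communication. With $O(\log M)$ databases they reached a cost polylogarithmic in $M$. Retrieval without privacy costs about $\log M$ bits. The central question since then has been whether a \emph{fixed} number of databases can provide information-theoretic privacy at polylogarithmic cost.

Progress on this question came in several steps. The polynomial exponents were improved in \cite{Ambainis,BIKR}. Matching-vector codes gave subpolynomial cost with three databases \cite{Yekhanin,Efremenko}, and then with two \cite{DvirGopi}; see \cite{GKS,GR} for more databases. All these costs are of the form $2^{(\log M)^{\Omega(1)}}$. Very recently, Ball, Podolskii and Prior \cite{BPP} gave a single-round two-database scheme of cost $2^{O((\log\log M)^2)}$, and listed polylogarithmic cost as an open problem. We know of no polylogarithmic scheme for any fixed number of databases, even with interaction and a small error. The known lower bounds for general schemes are constant multiples of $\log M$; see \cite{WdW} and the discussion in \cite{BPP}.

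A second line of work lets the messages grow, ignores the upload, and asks for the capacity, i.e., the best ratio of message size to download \cite{SJ,SJcolluding,SJmultiround}. This formulation has given exact answers for unreliable databases, a setting introduced in \cite{BeimelStahl}. Banawan and Ulukus \cite{BU} determined the single-round zero-error capacity with $B$ Byzantine and $T$ colluding databases; it is nontrivial when $N>2B+T$. The effects of a vanishing error probability and of multiple rounds were studied in \cite{WSS,YLK}, and coded storage in \cite{SunZhang}. The price of ignoring the upload is considerable: the scheme in \cite{BU} uses messages of $(N-2B)^M$ symbols. For a large number of short messages, one would like to know whether the same protection is available at a small \emph{total} cost.

In this paper, we answer both questions for multi-round schemes with exponentially small error and leakage. The scheme has three ingredients. First, we write the desired bit as a sum of $k=O(\log\log M)$ bits, which are the answers of $k$ virtual databases to individually uniform queries. Second, we construct a \emph{one-sided test}, with which two real databases check the user's guess of one such answer. If the guess is right, the databases learn nothing about the virtual query. If it is wrong, they may learn that query. Third, the user tests random guesses one after another and stops at the first wrong one. An attempt therefore exposes at most one virtual query, which is harmless. With probability $2^{-k}$ all the guesses are right, and the user has its bit. Since $2^k$ is polylogarithmic in $M$, the user can afford enough attempts.

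We use several earlier ideas. The first ingredient adapts the degree reduction of \cite{BPP}: the masked index, the masked products and the geometric decrease of the degree come from there. We use a binary code in place of their flat polynomials, and we assign each step to a new virtual database. Turning an entropy gap into a string that is either uniform or confined to a small set, by repeating and hashing, is a technique from statistical zero knowledge \cite{GSV}; it is connected to encodings with one-sided privacy in \cite{AR}. Emulating one party by several follows \cite{HM}, and reductions from error correction to error detection in PIR appear in \cite{EKN}. To our knowledge, the entropy gap that we obtain from a single virtual answer, and the use of one-sided tests to remove all but two databases, are new to PIR.

\section{Problem Formulation}
Consider $N$ databases, each of which stores the same $M$ one-bit messages. By padding, we may assume that $M=2^m$ with $m\geq2$. We identify the contents with a function $f:\F^m\to\F$. The user holds an index $x\in\F^m$ and wants $f(x)$. Logarithms are to base $2$, $h(\cdot)$ is the binary entropy function, $[n]=\{1,\dots,n\}$, and distances between distributions are in total variation.

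A scheme proceeds in rounds. In each round, the user sends queries to the databases over private channels and receives their answers. The queries may depend on $x$, on the user's private randomness, and on earlier answers. An honest database answers with a deterministic function of $f$ and of the queries it has received, and the length of an answer is determined by the query. The databases share no randomness. At the end, the user outputs a bit or a failure symbol $\bot$. The \emph{cost} of a scheme is the largest total number of bits sent in both directions.

An \emph{adversary} controls a set $\ca$ of databases, and the remaining databases are honest. The adversary is computationally unbounded, knows $f$, and sees all queries sent to $\ca$. It chooses the answers of $\ca$ arbitrarily, and may also leave queries unanswered. Let $V^{[x]}$ be the transcript of all queries to and answers from $\ca$ when the index is $x$.

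An $(N,T,B,\epsilon)$ scheme satisfies two constraints for every $f$. The $T$-privacy constraint requires, for every adversary with $|\ca|\le T$,
\begin{align}\label{privacy}
\big\|V^{[x]}-V^{[x']}\big\|\le\epsilon,\qquad\text{for all } x,x'.
\end{align}
The reliability constraint requires, for every adversary with $|\ca|\le B$,
\begin{align}\label{reliability}
\Pr[\text{output}\ne f(x)]\le\epsilon,\qquad\text{for all } x.
\end{align}

We allow the colluding databases in (\ref{privacy}) to deviate because, in a multi-round scheme, false answers could be used to provoke revealing queries. In \cite{BU}, $T$ colluding and $B$ Byzantine databases are present together and may be disjoint. This situation is covered by replacing $T$ with $T+B$, even if all $T+B$ databases pool what they see.

\section{Main Results and Discussions}
Our main result concerns two databases.

\begin{theorem}\label{thm1}
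For all $M$ and all integers $\lambda\ge1$, there is a $(2,1,0,2^{-\lambda})$ scheme with cost
\begin{align}
O\big(\lambda^2\log^{34}M\big)
\end{align}
and $O(\log\log M)$ rounds. Moreover, if one database deviates arbitrarily, then the output is $f(x)$ or $\bot$, except with probability $2^{-\lambda}$.
\end{theorem}

The second result determines when such a cost is possible with Byzantine and colluding databases.

\begin{theorem}\label{thm2}
Fix $N\ge1$, $T\ge1$ and $B\ge0$.
\begin{enumerate}
\item If $N>B+\max\{B,T\}$, then for all $M$ and $\lambda$ there is an $(N,T,B,2^{-\lambda})$ scheme with cost $(\lambda\log M)^{O(1)}$ and $O\big((\log\log M+\log\lambda)^{\max\{B,T\}}\big)$ rounds. The implied constants depend only on $N$.
\item If $2B<N\le B+T$, then every $(N,T,B,\epsilon)$ scheme with $\epsilon\le\frac14$ has cost at least $(1-h(2\epsilon))M$.
\item If $N\le2B$, then there is no $(N,T,B,\epsilon)$ scheme with $\epsilon<\frac12$.
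\end{enumerate}
\end{theorem}

It is an old question whether the communication needed for unconditionally secure computation must grow with the computational complexity of the function; see \cite{IK}. The known connection between that question and PIR \cite{IK,BIKK} now gives an answer for any fixed number of parties.

\begin{corollary}\label{cor}
Fix the number of parties. Every function $f:\F^m\to\F$, with its input bits distributed among the parties, can be computed with statistical security $2^{-\lambda}$ and communication $(\lambda m)^{O(1)}$. This holds against any semi-honest minority given private channels, and against any semi-honest proper subset given $(\lambda m)^{O(1)}$ ideal oblivious transfers.
\end{corollary}

Section~\ref{achievability} proves Theorem~\ref{thm1}, the first part of Theorem~\ref{thm2}, and Corollary~\ref{cor}. Section~\ref{converse} proves the other two parts of Theorem~\ref{thm2}. Some remarks are in order.

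\begin{remark}
The scheme of \cite{BPP} has one round, zero error and perfect privacy. Ours has a smaller cost, but it uses interaction and allows an exponentially small error. In particular, it does not give a locally decodable code. The user's computation is polynomial in $\lambda\log M$. The computation of the databases is not efficient: the direct implementation takes time exponential in a polynomial of $\lambda\log M$. We have not tried to optimize the exponent $34$.
\end{remark}

\begin{remark}
With $T+B$ in place of $T$, the condition in Theorem~\ref{thm2} becomes $N>2B+T$. Thus, the cost is polylogarithmic throughout the range in which \cite{BU} obtains a nontrivial capacity. Messages of $L$ bits can be retrieved bit by bit, with $\lambda$ increased by $\lceil\log L\rceil$. The resulting rate is inverse polylogarithmic, so our result complements the capacity results, which are the relevant ones for very long messages.
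\end{remark}

\begin{remark}
If the two databases follow the scheme, privacy can be made perfect, provided that the cost is measured in expectation. Take $2^{-\lambda}\le M^{-2}$ and $\gamma=1/M$. For a given database, let $P_x$ be the distribution of the sequence of queries that it receives. Then $Z=\sum_v\max_xP_x(v)\le1+\gamma$. Hence, with $P^*=\max_xP_x/Z$,
\begin{align}
C_x=\frac{(1-\gamma)P^*-(1-2\gamma)P_x}{\gamma}
\end{align}
is a probability distribution. Add a preliminary round in which each database, exclusively and with probability $\gamma$, is asked for all of $f$. If neither is asked, the user runs the scheme. If one is asked, the user knows $f$, and sends the other a sequence of queries drawn from that database's $C_x$. Each database now sees either the request for $f$ or a sample of $P^*$, whatever $x$ is. The expected cost grows by $O(1)$.
\end{remark}

\section{Achievability Proof}\label{achievability}
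We first collect some tools and explain the scheme on an example. We then construct and analyze the two-database scheme, and finally extend it to $N$ databases.

\subsection{Preliminaries}
We need two standard results.

\begin{lemma}[Hoeffding's inequality \cite{Hoeffding}]\label{lem:hoeffding}
Let $Z_1,\dots,Z_s$ be independent, with values in $[0,c]$ and common mean $\bar z$. Then each of the events $\sum_jZ_j>s(\bar z+\delta)$ and $\sum_jZ_j<s(\bar z-\delta)$ has probability at most $\exp(-2s\delta^2/c^2)$.
\end{lemma}

A uniformly random binary $t\times a$ Toeplitz matrix $H$ is described by $t+a-1$ bits, and satisfies $\Pr[H\xi=H\xi']=2^{-t}$ for all $\xi\ne\xi'$. We write $U$ for an independent uniform vector in $\F^t$.

\begin{lemma}[Leftover hashing \cite{HILL}]\label{lem:hash}
Let $X\in\F^a$ be independent of $H$ and have distribution $P$. If $\Pr[P(X)>2^{-c}]\le\gamma$, then $\|(H,HX)-(H,U)\|\le\gamma+2^{(t-c)/2}$.
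\end{lemma}
This form follows from the usual one by conditioning on the event $P(X)\le2^{-c}$.

A \emph{system} is a randomized process that exchanges messages with an adversary for a bounded number of rounds, and ends by announcing an outcome. For instance, given $f$ and $x$, the user together with the honest databases is a system whose outcome is the user's output. Two systems are \emph{$\epsilon$-close} if, for every adversary, the two distributions of the pair (transcript, outcome) are within distance $\epsilon$. It suffices to check this for deterministic adversaries.

\begin{lemma}[Substitution]\label{lem:sub}
Suppose that an experiment makes at most $c$ calls to systems, in any interleaving. Each call uses fresh randomness, has an input that is determined before it starts, and affects the experiment only through its messages and its outcome. If each called system is replaced by one that is $\epsilon$-close to it for every input, then the distribution of the result of the experiment changes by at most $c\epsilon$.
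\end{lemma}
\begin{Proof}
Replace the calls one at a time. For a given call, fix all other randomness, including that of the other calls. This determines whether the call is made and what its input is. The rest of the experiment is then a deterministic adversary for this call, and the result is a function of the call's transcript and outcome.
\end{Proof}

The following property is stronger than privacy and is preserved when we combine schemes.

\begin{definition}\label{def:protected}
A scheme is \emph{$\epsilon$-protected} if the following hold for every $f$.
\begin{itemize}
\item[(P1)] If all databases are honest, then for every $x$ the output is $f(x)$ with probability at least $1-\epsilon$.
\item[(P2)] Suppose that one given database is honest and the adversary controls all the others. There is a system $\Sim$, not depending on $x$, whose outcome is ``deliver'' or ``abort''. For every $x$, the scheme is $\epsilon$-close to $\Sim$, where ``deliver'' is read as $f(x)$ and ``abort'' as $\bot$.
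\end{itemize}
\end{definition}
By (P2), as long as one database is honest, the adversary's transcripts for any two indices are within distance $2\epsilon$, and the user outputs a wrong bit with probability at most $\epsilon$. This includes adversaries that control fewer databases, since an adversary may answer honestly.

\subsection{Motivating Example: Four Virtual Databases}
Suppose that the user can draw four strings $z_1,\dots,z_4$, each of which is uniform by itself, such that
\begin{align}
f(x)=f_1(z_1)+f_2(z_2)+f_3(z_3)+f_4(z_4),
\end{align}
where the functions $f_i$ are known to the databases. This is a PIR scheme for four databases. With two databases we cannot ask for the four terms, since any two of the $z_i$ may reveal $x$.

Assume for now that the user can test a guess $b_i$ of $f_i(z_i)$, such that a database sees only noise if the guess is right, and may learn $z_i$ if it is wrong. The user draws uniform guesses, tests them in order, and stops at the first wrong one. Table~\ref{table} lists the possibilities. Neither the probability of a row nor the distribution of what is seen in that row depends on $x$. In the last row, the user knows that $f(x)=b_1+b_2+b_3+b_4$. In the other rows, it starts again with fresh strings.

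\begin{table}[h]
\centering
\caption{What a database sees in one attempt with four virtual databases.}
\label{table}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
First wrong guess & Probability & Test 1 & Test 2 & Test 3 & Test 4\\
\hline
1 & $1/2$ & $z_1$ & -- & -- & --\\
2 & $1/4$ & noise & $z_2$ & -- & --\\
3 & $1/8$ & noise & noise & $z_3$ & --\\
4 & $1/16$ & noise & noise & noise & $z_4$\\
\hline
none & $1/16$ & noise & noise & noise & noise\\
\hline
\end{tabular}
\end{table}

To test a guess $b$ of $g(z)$, decompose $g$ in the same way, as $g(z)=\sum_{j=1}^4g_j(\tau_j)$. Here the $\tau_j$ are computed from $z$ and a uniform string $\rho$. The user draws four bits $\sigma_j$ with sum $b+1$, and a uniform $I\in[4]$. It asks the first database for the single term $g_I(\tau_I)$, and computes $Y=g_I(\tau_I)+\sigma_I$.

The bit $Y$ is a random coordinate of the vector $E=(g_j(\tau_j)+\sigma_j)_{j\in[4]}$. This vector is uniform among the vectors of odd weight if the guess is right, and among those of even weight if it is wrong. In both cases $Y$ is unbiased, so the user learns nothing. However, for fixed $g$, $z$ and $b$,
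\begin{align}
H(Y\mid\rho,\sigma)=\begin{cases}h(1/4)\approx0.811,&\text{if the guess is right},\\ 6/8=0.75,&\text{if the guess is wrong}.\end{cases}
\end{align}
The user collects many independent samples $(\rho,\sigma,Y)$, and hashes them to a length between the two possible entropies. It sends the hash to the second database. If the guess is right, the hash is nearly uniform. If it is wrong, the hash almost surely lies in a small set. This set remains small when we take the union over all $z$, so the second database, which knows $g$, can recognize it and raise an alarm.

With $k$ terms in place of four, both the success probability of an attempt and the entropy gap are roughly $2^{-k}$. We therefore need a decomposition with $k=O(\log m)$.

\subsection{General Achievable Scheme for Two Databases}

\subsubsection{The Virtual Databases}
For $x\in\F^m$, define a map on pairs $(\alpha,\beta)\in\F^m\times\F^{m\times m}$ by
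\begin{align}
\pi_x(\alpha,\beta)=(u,\mathbf V),\qquad u=x+\alpha,\qquad \mathbf V=\beta+u\alpha^{\top}.
\end{align}
This map is a bijection for every $x$. The degree of a Boolean function is the degree of its multilinear polynomial over $\F$, and the zero function has degree $-1$. We write $u_S=\prod_{a\in S}u_a$, and similarly for other vectors.

\begin{lemma}[Degree reduction]\label{lem:degree}
Let $F:\F^m\to\F$ have degree at most $d\ge0$, and let $r=\lfloor d/9\rfloor$. There is a Boolean function $\Phi_F$ such that, for every fixed $(\alpha,\beta)$, the function $x\mapsto F(x)+\Phi_F(\pi_x(\alpha,\beta))$ has degree at most $d-r-1$.
\end{lemma}
\begin{Proof}
For fixed $\alpha$, the degree in $x$ equals the degree in $u$. Expanding $F(u+\alpha)$ gives a sum of monomials $u_S\alpha_J$ with $|S|+|J|\le d$. Those with $|S|\le d-r-1$ need no treatment. For each of the others, we construct a function of $(u,\mathbf V)$ that equals $u_S\alpha_J$ up to terms of degree at most $d-r-1$ in $u$. We then let $\Phi_F$ be the sum of these functions.

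If $J$ is empty, take $u_S$. Otherwise, $1\le|J|\le r$ and $|S|\ge d-r\ge8r$. There is a matrix $G\in\F^{S\times J}$ that maps every nonzero vector to a vector of weight more than $2r$. Indeed, if we fill $8r$ rows at random, the probability of failure is at most $2^r\cdot2^{8rh(1/4)}\cdot2^{-8r}<1$. For $v\in\F^S$, let $\chi(v)=1$ if $v$ is within Hamming distance $r$ of $G\mathbf 1$, and $\chi(v)=0$ otherwise. For $a\in S$, put
\begin{align}
y_a=\sum_{l\in J}G_{al}\alpha_l,\qquad\eta_a=\sum_{l\in J}G_{al}\beta_{al}.
\end{align}
The vector $y$ is a codeword, and it equals $G\mathbf1$ exactly when $\alpha_J=1$. By the minimum distance, $\chi(v)=\alpha_J$ for every $v$ within distance $r$ of $y$.

For $a\in S$ and $c\in\F$, the following quantity is a function of $(u,\mathbf V)$:
\begin{align}
w_a(c)=\sum_{l\in J}G_{al}\mathbf V_{al}+(1+c)u_a=\eta_a+u_a\cdot\mathbf 1\{c=y_a\}.
\end{align}
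The function that we use is
\begin{align}\label{gadget}
\sum_{v\in\F^S}\chi(v)\prod_{a\in S}w_a(v_a)=\sum_{C\subseteq S}\eta_C\,u_{S\setminus C}\sum_{v:\ v=y\text{ on }S\setminus C}\chi(v).
\end{align}
If $|C|\le r$, the last sum equals $2^{|C|}\alpha_J$. This is $\alpha_J$ when $C$ is empty, and $0$ otherwise. The terms with $|C|>r$ have degree at most $d-r-1$ in $u$, and their coefficients depend only on $(\alpha,\beta)$.
\end{Proof}

Let $k(m)$ be the smallest even integer that is at least $1+\log_{9/8}m$, and let $\mu(m)=k(m)(m+m^2)$. Then
\begin{align}\label{ksize}
m\le2^{k(m)}\le8m^{5.89},\qquad\mu(m)=O(m^2\log m).
\end{align}
With $k=k(m)$, we view a string $\rho\in\F^{\mu(m)}$ as a list $(\rho_1,\dots,\rho_k)$ of pairs $(\alpha,\beta)$. Define the $i$th virtual query as
\begin{align}
q_i(x,\rho)=(\rho_1,\dots,\rho_{i-1},\pi_x(\rho_i),\rho_{i+1},\dots,\rho_k).
\end{align}

\begin{lemma}[Decomposition]\label{lem:decomp}
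For every $f:\F^m\to\F$, there are functions $f_1,\dots,f_k:\F^{\mu(m)}\to\F$ such that
\begin{align}\label{decomp}
f(x)=\sum_{i=1}^kf_i(q_i(x,\rho)),\qquad\text{for all }x,\rho.
\end{align}
If $\rho$ is uniform, then $q_i(x,\rho)$ is uniform for every $i$ and $x$.
\end{lemma}
\begin{Proof}
Let $F_0=f$. Given the function $F_{i-1}$, which depends on $\rho_1,\dots,\rho_{i-1}$, define
\begin{align}
F_i(x)=F_{i-1}(x)+\Phi_{F_{i-1}}(\pi_x(\rho_i)).
\end{align}
Here we apply Lemma~\ref{lem:degree} with $d=\deg F_{i-1}$, and we take $\Phi_0=0$. The added term is a function of the first $i$ entries of $q_i(x,\rho)$, which defines $f_i$. Each step turns a degree $d\ge0$ into a degree smaller than $8d/9$. Hence $F_{k-1}$ is constant and $F_k=0$, which is (\ref{decomp}). Uniformity holds because $\pi_x$ is a bijection.
\end{Proof}

\subsubsection{The One-Sided Test}
The test relies on the following gap. For $p\in\{0,1\}$, let $h_p(k)$ be the average of $h(|E|/k)$ over all $E\in\F^k$ whose weight $|E|$ has parity $p$.

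\begin{lemma}[Entropy gap]\label{lem:gap}
For every even $k\ge2$, we have $h_1(k)-h_0(k)\ge2^{-k}k^{-2}$.
\end{lemma}
\begin{Proof}
We have $h(w/k)=\log k-\frac1k\big(w\log w+(k-w)\log(k-w)\big)$. The constant term cancels in an alternating binomial sum. Since $k$ is even, the other two terms contribute equally. Therefore,
\begin{align}
h_1(k)-h_0(k)=-2^{1-k}\sum_{w=0}^k(-1)^w\binom kwh\Big(\frac wk\Big)=\frac{2^{2-k}}{k\ln2}\,\Sigma,
\end{align}
where $\Sigma=\sum_{w=1}^k(-1)^w\binom kww\ln w$. Put $c_w=(-1)^{w+1}\binom kww$, so that $\sum_wc_w=0$. Integration by parts and Frullani's integral give
\begin{align}
\int_0^\infty\frac{(1-e^{-y})^k}{y^2}\,dy=\int_0^\infty\frac1y\sum_{w=1}^kc_we^{-wy}\,dy=-\sum_{w=1}^kc_w\ln w=\Sigma.
\end{align}
For $y\ge k$, we have $(1-e^{-y})^k\ge1-ke^{-k}\ge\frac12$. Thus $\Sigma\ge\frac1{2k}$, and the claim follows.
\end{Proof}

Fix a function $g:\F^\nu\to\F$ that both databases know, with $\nu\ge2$, and an integer $\kappa\ge1$. The user holds a point $z\in\F^\nu$ and a guess $b$, which is \emph{right} if $b=g(z)$ and \emph{wrong} otherwise. Let $k'=k(\nu)$ and $\mu'=\mu(\nu)$. Let $g_j$ and $q'_j$, $j\in[k']$, be the functions and the virtual queries that Lemma~\ref{lem:decomp} gives for $g$. Write $h_p=h_p(k')$, and set
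\begin{align}\label{params}
\ell=\mu'+k'-1,\quad\delta=\frac1{8k'^2\,2^{k'}},\quad s=\frac{\kappa k'^2}{\delta^2},\quad t=\big\lceil s(\ell+h_0+4\delta)\big\rceil.
\end{align}
By Lemma~\ref{lem:gap}, $h_1\ge h_0+8\delta$. We also have $s\delta\ge4\kappa/\delta\ge4\kappa$.

A \emph{sample} is generated as follows. Draw independently a uniform $\rho\in\F^{\mu'}$, a uniform $\sigma\in\F^{k'}$ subject to $\sum_j\sigma_j=b+1$, and a uniform $I\in[k']$. The \emph{probe} is the pair $(I,q'_I(z,\rho))$, which is uniform in $[k']\times\F^{\mu'}$. The sample is the string of $\ell+1$ bits
\begin{align}\label{sample}
(\rho,\sigma_1,\dots,\sigma_{k'-1},Y),\qquad Y=g_I(q'_I(z,\rho))+\sigma_I.
\end{align}
Let $X$ be the concatenation of $s$ independent samples, and let $P_{z,b}$ be its distribution. Define
\begin{align}
\cx_0=\Big\{\xi:\ P_{z,g(z)+1}(\xi)\ge2^{-s(\ell+h_0+\delta)}\ \text{for some }z\in\F^\nu\Big\}.
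\end{align}
For $j\in\{1,2\}$, let $\cx_j$ consist of the strings obtained from a member of $\cx_0$ by flipping at most $j\kappa$ of its $s$ bits $Y$. These sets depend on $g$, but not on the user's input. Below, $H$ is a fresh random Toeplitz matrix of size $t\times s(\ell+1)$.

\begin{lemma}\label{lem:samples}
Let $X$ have distribution $P_{z,b}$.
\begin{itemize}
\item[(a)] If the guess is wrong, then $\Pr[X\notin\cx_0]\le2^{-\kappa}$.
\item[(b)] If the guess is right, then $\Pr[X\in\cx_2]\le2\cdot2^{-\kappa}$ and $\|(H,HX)-(H,U)\|\le2\cdot2^{-\kappa}$.
\item[(c)] For every $\xi\notin\cx_1$, we have $\Pr[H\xi\in H\cx_1]\le2^{-\kappa}$. Also, $\Pr[U\in H\cx_1]\le2^{-\kappa}$.
\end{itemize}
\end{lemma}
\begin{Proof}
We first bound the sets. Each distribution contributes at most $2^{s(\ell+h_0+\delta)}$ strings to $\cx_0$, and there are $2^\nu$ distributions. The number of ways to flip at most $2\kappa$ out of $s$ bits is at most $(es/2\kappa)^{2\kappa}\le\delta^{-6\kappa}$. By (\ref{ksize}), $\nu\le1/\delta$, and hence $\nu+6\kappa\log(1/\delta)\le4\kappa/\delta\le s\delta$. Consequently,
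\begin{align}\label{setsize}
|\cx_1|\le|\cx_2|\le2^{s(\ell+h_0+2\delta)}.
\end{align}
Both probabilities in (c) are at most $|\cx_1|2^{-t}\le2^{-2s\delta}\le2^{-\kappa}$.

For one sample, let $E_j=g_j(q'_j(z,\rho))+\sigma_j$. By (\ref{decomp}), $E$ is uniform among the vectors of parity $p=g(z)+b+1$. The first $\ell$ bits of the sample are uniform and determine $E$. Given these bits, $Y=E_I$ equals $1$ with probability $|E|/k'$. Thus, the negative logarithm of the probability of the sample is $\ell+Z$, where $0\le Z\le\log k'$ and $\mathbb E[Z]=h_p$. By Lemma~\ref{lem:hoeffding} and the choice of $s$, the quantity $-\log P_{z,b}(X)$ exceeds $s(\ell+h_p+\delta)$ with probability at most $2^{-\kappa}$. It falls below $s(\ell+h_p-\delta)$ with probability at most $2^{-\kappa}$ as well.

If the guess is wrong, then $p=0$, and (a) follows. If it is right, then $p=1$, and so
\begin{align}\label{flat}
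\Pr\Big[P_{z,b}(X)>2^{-s(\ell+h_0+7\delta)}\Big]\le2^{-\kappa}.
\end{align}
Together with (\ref{setsize}), this gives $\Pr[X\in\cx_2]\le2^{-\kappa}+2^{-5s\delta}$. Together with Lemma~\ref{lem:hash}, it bounds the distance in (b) by $2^{-\kappa}+2^{(1-3s\delta)/2}$. Both bounds are at most $2\cdot2^{-\kappa}$.
\end{Proof}

We now describe the test. To guard against a deviating database, we run the procedure from the example in both directions, and we check the answers with decoys. The following steps are carried out for $n=1$ and $n=2$ simultaneously, with independent randomness. We write $\bar n$ for the other database.
\begin{enumerate}
\item \emph{Probing (first round):} The user draws the randomness for $s$ samples. For each sample, it also draws an independent uniform \emph{decoy} in $[k']\times\F^{\mu'}$. It sends the probe and the decoy, in uniformly random order, to database $n$. It sends the decoy alone to database $\bar n$. The honest answer to a query $(I,\tau)$ is $g_I(\tau)$.
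\item \emph{Checking:} If the databases disagree on any decoy, the outcome is \emph{abort}. Otherwise, the user forms the string $\tilde X_n$ as in (\ref{sample}), using the answers of database $n$ to the probes.
\item \emph{Judging (second round):} The user draws a matrix $H_n$ and sends $(H_n,H_n\tilde X_n)$ to database $\bar n$. The honest answer to a query $(H,y)$ is an \emph{alarm} if $y\in H\cx_1$, and no alarm otherwise.
\end{enumerate}
A missing answer in either round gives the outcome \emph{abort}. If there is no abort, the outcome is \emph{accept} when neither database raises an alarm, and \emph{reject} otherwise. The cost of the test is $O(s\ell)$.

\subsubsection{The Retrieval Scheme}
Let $k=k(m)$, and let $f_1,\dots,f_k$ be given by Lemma~\ref{lem:decomp}. Set
\begin{align}\label{outer}
\nu=\mu(m),\qquad\kappa=2(\lambda+2k+3),\qquad R=\kappa2^k.
\end{align}
The user runs $R$ independent attempts in parallel.
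\begin{enumerate}
\item \emph{Initialization:} For each attempt, the user draws a uniform $\rho\in\F^\nu$ and uniform bits $b_1,\dots,b_k$, and sets $z_i=q_i(x,\rho)$. All attempts start alive.
\item \emph{Testing:} In phase $i=1,\dots,k$, for each attempt that is alive, the user tests the guess $b_i$ for the function $f_i$ at the point $z_i$. The attempt stays alive only if the test accepts. For a dead attempt, the user sends the same number of queries, all set to zero, and ignores the values of the answers.
\item \emph{Halting:} If any test aborts or any answer is missing, the user stops at once and outputs $\bot$.
\item \emph{Decoding:} If some attempt is alive after phase $k$, the user outputs $b_1+\dots+b_k$ for the first such attempt. Otherwise, it outputs $\bot$.
\end{enumerate}

\subsection{Reliability, Privacy, and the Cost}
By symmetry, assume that database 2 is honest and that the adversary controls database 1. We first compare the test with an \emph{ideal test}. The ideal test has a single input $\omega$, which is a special symbol $*$ if the guess is right, and the point $z$ if the guess is wrong. It is the following system.
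\begin{itemize}
\item In the first round, it sends $s$ pairs of queries and $s$ single queries, all independent and uniform in $[k']\times\F^{\mu'}$. It secretly marks a uniformly random member of each pair. It aborts if the adversary answers a marked query or a single query incorrectly.
\item In the second round, it sends $(H,U)$ if $\omega=*$. If $\omega=z$, it sends $(H,HX)$ for a fresh $X$ with distribution $P_{z,g(z)+1}$.
\item It aborts if an answer is missing in either round. Otherwise, it accepts if $\omega=*$ and the adversary raises no alarm, and it rejects in all other cases.
\end{itemize}

\begin{lemma}\label{lem:test}
For all $g$, $z$ and $b$, the test is $6\cdot2^{-\kappa}$-close to the ideal test.
\end{lemma}
\begin{Proof}
Fix a deterministic adversary. The probes and the decoys are independent and uniform. Hence the first round, including the decision to abort, has exactly the ideal distribution, with the decoys as the marked queries. In particular, the order within each pair is independent of the queries that the adversary sees.

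Let $X_1$ be the string that the user would form from correct answers of database 1. In each pair in which the adversary gives a false answer, it answers the decoy falsely with probability at least $\frac12$, independently of the other pairs. Therefore, the probability that there is no abort in the first round while $\tilde X_1$ and $X_1$ differ in more than $\kappa$ bits is at most $2^{-\kappa}$.

Suppose that there is no abort in the first round and that they differ in at most $\kappa$ bits, and consider the verdict of database 2. If the guess is wrong and $X_1\in\cx_0$, then $\tilde X_1\in\cx_1$, so database 2 raises an alarm. If the guess is right and $X_1\notin\cx_2$, then $\tilde X_1\notin\cx_1$. Since $H_1$ is independent of $\tilde X_1$, Lemma~\ref{lem:samples}(c) shows that database 2 then raises an alarm with probability at most $2^{-\kappa}$. By Lemma~\ref{lem:samples}(a) and (b), we may thus replace the verdict of database 2 by the truth, i.e., an alarm exactly when the guess is wrong. The total change in distribution is at most $4\cdot2^{-\kappa}$.

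Finally, database 2 answers its probes correctly. So $\tilde X_2$ has distribution $P_{z,b}$, and it is independent of the adversary's first round and of the decision to abort. If the guess is wrong, the second message is exactly the ideal one. If it is right, replacing that message by $(H,U)$ costs at most $2\cdot2^{-\kappa}$, by Lemma~\ref{lem:samples}(b). What remains is the ideal test.
\end{Proof}

\begin{lemma}\label{lem:two}
The retrieval scheme is $2^{-\lambda}$-protected.
\end{lemma}
\begin{Proof}
Replace all tests by ideal tests. By Lemmas~\ref{lem:sub} and~\ref{lem:test}, the resulting system is $6Rk2^{-\kappa}$-close to the scheme.

Consider one attempt, and put $e_i=b_i+f_i(z_i)$. The bits $e_1,\dots,e_k$ are uniform and independent of $\rho$. Let $i^*$ be the first $i$ with $e_i=1$, or $i^*=k+1$ if there is none. The ideal tests in the phases before $i^*$ have input $*$. The ideal test in phase $i^*$, if it is reached, has input $z_{i^*}$, and it never accepts. No later test is run for this attempt. The interaction therefore depends on $x$, $\rho$ and the guesses only through $i^*$ and, when $i^*\le k$, through $z_{i^*}$.

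The distribution of $i^*$ does not depend on $x$. Since $i^*$ is independent of $\rho$, Lemma~\ref{lem:decomp} shows that $z_{i^*}$ is uniform given any value $i^*\le k$. So we can generate these quantities, independently for all attempts, without knowing $x$. Let $\Sim$ do so and run the ideal tests. It announces ``deliver'' if it has not halted and some attempt is alive at the end, and ``abort'' otherwise. An attempt can be alive at the end only if $i^*=k+1$, and then $\sum_ib_i=\sum_if_i(z_i)=f(x)$ by (\ref{decomp}). This proves (P2) with error $6Rk2^{-\kappa}$.

For (P1), let the adversary answer honestly. Then no ideal test aborts. By Lemma~\ref{lem:samples}(c), an ideal test with input $*$ rejects with probability at most $2^{-\kappa}$. The probability that no attempt has $i^*=k+1$ is $(1-2^{-k})^R\le2^{-\kappa}$. Hence (P1) holds with error $(7Rk+1)2^{-\kappa}$.

Both errors are at most $8k\kappa2^{k-\kappa}\le2^{2k+3-\kappa/2}=2^{-\lambda}$, where we used $\kappa\le2^{\kappa/2}$.
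\end{Proof}

It remains to count the cost. The scheme has $2k=O(\log m)$ rounds and room for $Rk$ tests. By (\ref{params}) and (\ref{outer}), its cost is
\begin{align}
O(Rk\,s\ell)=O\big(\kappa^2\,k\,2^k\cdot k'^6\,4^{k'}\mu'\big).
\end{align}
By (\ref{ksize}), we have $2^k=O(m^{5.89})$, $4^{k'}\mu'=O(\nu^{13.78}\log\nu)$ and $\nu=O(m^2\log m)$. Also, $\kappa=O(\lambda\log m)$. The cost is therefore $\lambda^2m^{33.45}(\log m)^{O(1)}=O(\lambda^2m^{34})$. Applying Lemma~\ref{lem:two} with $\lambda+1$ in place of $\lambda$ proves Theorem~\ref{thm1}.

\subsection{Colluding and Byzantine Databases}
We use two further features of the two-database scheme, which we call $\Pi_2$. First, until the user halts, each database receives a fixed positive number of queries in each round. Second, each honest answer is one bit, and it depends only on $f$ and on the query, once we label each query with its phase and its type. After padding the queries to a common length $\nu^*=(\lambda m)^{O(1)}$, honest answers are thus the values of one function $a_f:\F^{\nu^*}\to\F$. We can retrieve such a value by another PIR scheme, with $a_f$ as the contents.

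\begin{lemma}\label{lem:many}
For every fixed $n\ge2$, there is a $2^{-\lambda}$-protected scheme $\Pi_n$ for $n$ databases, with cost $(\lambda m)^{O(1)}$ and $O\big((\log m+\log\lambda)^{n-1}\big)$ rounds.
\end{lemma}
\begin{Proof}
We use induction on $n$, starting from Lemma~\ref{lem:two}. In $\Pi_{n+1}$, the user runs $\Pi_2$ with parameter $\lambda+1$, and database $n+1$ plays the first role. The second role is emulated by databases $1,\dots,n$. For each query $\tau$ meant for that role, the user retrieves $a_f(\tau)$ from them by a call to $\Pi_n$. The calls of one round are run in parallel, and the output $\bot$ is treated as a missing answer. Let $c=(\lambda m)^{O(1)}$ bound the number of calls. We give each call the parameter $\lambda+1+\lceil\log c\rceil$. The bounds on the cost and on the rounds follow, and (P1) follows by a union bound. For (P2) there are two cases.

Suppose that the honest database is $n+1$. The adversary, together with the user's side of the calls to $\Pi_n$, is then an adversary for the second role of $\Pi_2$. We let $\Sim$ run the system that (P2) provides for that role, and carry out the user's side of a call for each query that this system produces. It does not depend on $x$, and the error is at most $2^{-\lambda-1}$.

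Suppose instead that the honest database is among $1,\dots,n$. Replace each call by the system that (P2) provides for $\Pi_n$ with contents $a_f$. By Lemma~\ref{lem:sub}, this costs at most $2^{-\lambda-1}$. Each call now returns $a_f(\tau)$ or $\bot$. Neither its messages nor its choice between these two results depends on $\tau$, and the number of calls in a round is fixed. We are therefore looking at an execution of $\Pi_2$ with an honest second database and the following adversary for the first role. This adversary runs the replaced calls by itself, interacting with the original adversary, and withholds its answers whenever one of the calls aborts. Applying (P2) for $\Pi_2$ removes the dependence on $x$, at a further cost of $2^{-\lambda-1}$.
\end{Proof}

We can now prove the first part of Theorem~\ref{thm2}. Let $n=\max\{B,T\}+1$, so that $n\le N-B$. For every set of $n$ databases, the user runs an independent copy of $\Pi_n$, with parameter $\lambda+N+1$. The copies run in parallel, and a halt in one copy does not affect the others. The user outputs the first result that differs from $\bot$, if there is one, and $\bot$ otherwise. There are fewer than $2^N$ copies.

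An adversary that controls at most $\max\{B,T\}$ databases leaves an honest database in every copy. By Lemma~\ref{lem:sub}, we may replace all copies by the systems of (P2), at a total cost of at most $2^{-\lambda-1}$. The adversary's transcript then no longer depends on $x$, which gives (\ref{privacy}). After this replacement, no copy returns a wrong bit. If the adversary controls at most $B$ databases, some copy involves only honest databases, because $n\le N-B$. By (P1), that copy returns $f(x)$ except with probability $2^{-\lambda-1}$. This gives (\ref{reliability}).

\subsection{Secure Computation}
We prove Corollary~\ref{cor} by the reduction of \cite{IK,BIKK}. Let there be $n$ parties, and let party $i$ play database $i$ in $\Pi_n$. The user in $\Pi_n$ only samples random values, evaluates the maps $\pi_x$, multiplies by Toeplitz matrices, and compares bits. It is therefore described by a randomized Boolean circuit of size $(\lambda m)^{O(1)}$, up to an arbitrarily small exponential error in sampling the indices $I$.

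The parties secret-share $x$ and evaluate this circuit jointly. They use the protocol of \cite{BGW} for an honest majority, or that of \cite{GMW,Goldreich} with oblivious transfer. For fixed $n$, these protocols have communication linear in the size of the circuit. They allow a value to be supplied by, or opened to, a chosen party, and they reveal nothing else to a semi-honest coalition of the permitted size. Each query is opened only to the party for which it is meant. That party computes the answer locally and supplies it to the circuit. At the end, the output is opened.

Beyond its inputs and the output, a coalition thus learns only the queries sent to its members. By (P2), these can be simulated without $x$. By (P1), the output is correct except with exponentially small probability. This proves the corollary.

\section{Converse Proof}\label{converse}
We prove the second and third parts of Theorem~\ref{thm2}. Both use the standard observation that the user cannot tell which of two groups of databases holds the true contents, as in the converse of \cite{BU}.

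Suppose first that $N\le2B$. Split the databases into two groups of size at most $B$. Let the first group answer as if the contents were all zeros, and the second as if they were all ones. Either group could be the Byzantine one. By (\ref{reliability}), the output must be $0$ with probability at least $1-\epsilon$, and also $1$ with probability at least $1-\epsilon$. Hence $\epsilon\ge\frac12$.

Now suppose that $2B<N\le B+T$. We reduce the problem to that of a single database, and follow the argument of \cite{CGKS} for that case. Let $\ct$ be a set of $N-B\le T$ databases. For a function $g:\F^m\to\F$, consider the execution in which the databases in $\ct$ answer as if they stored $g$, and the other $B$ databases answer as if they stored the zero function. Let $V^{[x]}$ be the transcript of $\ct$. This execution has two interpretations.
\begin{enumerate}
\item The true contents are $g$, and the databases outside $\ct$ are Byzantine. By (\ref{reliability}), the output is $g(x)$ with probability at least $1-\epsilon$.
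\item The true contents are zero, and the adversary controls $\ct$. By (\ref{privacy}), for each $g$, the distributions of $V^{[x]}$ for any two indices are within distance $\epsilon$.
\end{enumerate}

Let $g$ be uniformly random, and let $S$ be the user's randomness. For fixed $x$ and $v$, the event $V^{[x]}=v$ is the intersection of a condition on $S$ and a condition on $g$. The first says that the user produces the queries in $v$ when given the answers in $v$, and the second says that these answers are the ones for $g$. Hence $S$ and $g$ are independent given $V^{[x]}$. The output is a function of $S$ and $V^{[x]}$, so there is a function $\hat g_x$ of the transcript alone with
\begin{align}
\Pr\big[\hat g_x(V^{[x]})\ne g(x)\big]\le\epsilon.
\end{align}
Fix an index $x_0$. By the second interpretation, $\hat g_x(V^{[x_0]})$ differs from $g(x)$ with probability at most $2\epsilon$, for every $x$. If $D$ is the cost of the scheme, then
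\begin{align}
D&\ge H\big(V^{[x_0]}\mid S\big)\label{c1}\\
&\ge I\big(g;V^{[x_0]}\big)\label{c2}\\
&\ge M-\sum_xH\big(g(x)\mid V^{[x_0]}\big)\\
&\ge M\big(1-h(2\epsilon)\big).\label{c3}
\end{align}
Here, (\ref{c1}) holds because, given $S$, the transcript is determined by at most $D$ adaptively requested answer bits. The step (\ref{c2}) uses the independence of $g$ and $S$, and (\ref{c3}) is Fano's inequality. This completes the proof of Theorem~\ref{thm2}.

\section{Conclusions and Future Directions}
We showed that two non-colluding databases suffice for information-theoretic PIR with polylogarithmic total communication, using $O(\log\log M)$ rounds and an exponentially small error. With $T$ colluding and $B$ Byzantine databases, the cost is polylogarithmic if $N>B+\max\{B,T\}$. Otherwise, it is linear in $M$, or the problem is infeasible. The scheme combines a decomposition into $O(\log\log M)$ virtual answers, a test that is private whenever the tested guess is right, and the rule of stopping at the first wrong guess.

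The main remaining question is whether interaction is needed. Our scheme uses it twice: the hash depends on the answers to the probes, and each test is run only after the previous one has accepted. Removing the second dependence would give a constant number of rounds. A single-round scheme would give two-query locally decodable codes whose length and alphabet size are quasi-polynomial. It would also be valuable to reduce the exponent, to make the computation of the databases polynomial in $M$, and to obtain zero error. Finally, we do not know whether a fixed number of databases can achieve a constant retrieval rate when both the message length and the upload are polylogarithmic in $M$.

\begin{thebibliography}{99}
\bibitem{CGKS} B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan. Private information retrieval. \emph{Journal of the ACM}, 45(6):965--981, 1998.
\bibitem{Ambainis} A.~Ambainis. Upper bound on the communication complexity of private information retrieval. In \emph{ICALP}, 1997.
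\bibitem{BIKR} A.~Beimel, Y.~Ishai, E.~Kushilevitz, and J.-F.~Raymond. Breaking the $O(n^{1/(2k-1)})$ barrier for information-theoretic private information retrieval. In \emph{FOCS}, 2002.
\bibitem{Yekhanin} S.~Yekhanin. Towards 3-query locally decodable codes of subexponential length. \emph{Journal of the ACM}, 55(1), 2008.
\bibitem{Efremenko} K.~Efremenko. 3-query locally decodable codes of subexponential length. \emph{SIAM Journal on Computing}, 41(6), 2012.
\bibitem{DvirGopi} Z.~Dvir and S.~Gopi. 2-server PIR with subpolynomial communication. \emph{Journal of the ACM}, 63(4), 2016.
\bibitem{GKS} F.~Ghasemi, S.~Kopparty, and M.~Sudan. Improved PIR schemes using matching vectors and derivatives. In \emph{STOC}, 2025.
\bibitem{GR} A.~Gupte and S.~Ragavan. Exponentially fewer-server PIR from sparser $S$-decoding polynomials. arXiv:2607.22033, 2026.
\bibitem{BPP} M.~Ball, V.~Podolskii, and M.~Prior. Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483, 2026.
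\bibitem{WdW} S.~Wehner and R.~de~Wolf. Improved lower bounds for locally decodable codes and private information retrieval. In \emph{ICALP}, 2005.
\bibitem{SJ} H.~Sun and S.~A.~Jafar. The capacity of private information retrieval. \emph{IEEE Transactions on Information Theory}, 63(7), 2017.
\bibitem{SJcolluding} H.~Sun and S.~A.~Jafar. The capacity of robust private information retrieval with colluding databases. \emph{IEEE Transactions on Information Theory}, 64(4), 2018.
\bibitem{SJmultiround} H.~Sun and S.~A.~Jafar. Multiround private information retrieval: Capacity and storage overhead. \emph{IEEE Transactions on Information Theory}, 64(8), 2018.
\bibitem{BeimelStahl} A.~Beimel and Y.~Stahl. Robust information-theoretic private information retrieval. \emph{Journal of Cryptology}, 20(3), 2007.
\bibitem{BU} K.~Banawan and S.~Ulukus. The capacity of private information retrieval from Byzantine and colluding databases. arXiv:1706.01442, 2017.
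\bibitem{WSS} Q.~Wang, H.~Sun, and M.~Skoglund. The $\epsilon$-error capacity of symmetric PIR with Byzantine adversaries. arXiv:1809.03988, 2018.
\bibitem{YLK} X.~Yao, N.~Liu, and W.~Kang. The capacity of multi-round private information retrieval from Byzantine databases. arXiv:1901.06907, 2019.
\bibitem{SunZhang} R.~Sun and Y.~Zhang. The capacity of private information retrieval from coded storage systems with colluding, robust and Byzantine servers. arXiv:2610.37412, 2026.
\bibitem{GSV} O.~Goldreich, A.~Sahai, and S.~Vadhan. Can statistical zero knowledge be made non-interactive? or On the relationship of SZK and NISZK. In \emph{CRYPTO}, 1999.
\bibitem{AR} B.~Applebaum and P.~Raykov. On the relationship between statistical zero-knowledge and statistical randomized encodings. In \emph{CRYPTO}, 2016.
\bibitem{HM} M.~Hirt and U.~Maurer. Player simulation and general adversary structures in perfect multiparty computation. \emph{Journal of Cryptology}, 13(1), 2000.
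\bibitem{EKN} R.~Eriguchi, K.~Kurosawa, and K.~Nuida. On the optimal communication complexity of error-correcting multi-server PIR. In \emph{TCC}, 2022.
\bibitem{IK} Y.~Ishai and E.~Kushilevitz. On the hardness of information-theoretic multiparty computation. In \emph{EUROCRYPT}, 2004.
\bibitem{BIKK} A.~Beimel, Y.~Ishai, R.~Kumaresan, and E.~Kushilevitz. On the cryptographic complexity of the worst functions. In \emph{TCC}, 2014.
\bibitem{Hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association}, 58(301), 1963.
\bibitem{HILL} J.~H{\aa}stad, R.~Impagliazzo, L.~A.~Levin, and M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM Journal on Computing}, 28(4), 1999.
\bibitem{BGW} M.~Ben-Or, S.~Goldwasser, and A.~Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. In \emph{STOC}, 1988.
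\bibitem{GMW} O.~Goldreich, S.~Micali, and A.~Wigderson. How to play any mental game. In \emph{STOC}, 1987.
\bibitem{Goldreich} O.~Goldreich. \emph{Foundations of Cryptography, Volume II: Basic Applications}. Cambridge University Press, 2004.
\end{thebibliography}

\end{document}
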